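\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainlemma}[theorem]{Main Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\CC{\mathbb{C}}\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}\def\NN{\mathbb{N}}
\def\PP{\mathbb{P}}\def\LL{\mathbb{L}}\def\BB{\mathbb{B}}\def\DD{\mathbb{D}}
\def\calO{\mathcal{O}}\def\calC{\mathcal{C}}\def\calL{\mathcal{L}}\def\calN{\mathcal{N}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\begin{center}
{\Large\bf A dynamical Mordell--Lang property for two orbits\\[1mm] in higher dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a correspondence of dimension at least two which meets a product of two orbits in a Zariski dense set is invariant under a pair of iterates. The maps are arbitrary rational maps of dynamical degree greater than one. The orbits are assumed to be eventually unramified modulo one prime, which is automatic for \'etale maps.
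\end{abstract}

\section{Introduction}

Ghioca, Tucker and Zieve showed in \cite{GTZ08} and \cite{GTZ12} that two complex polynomials of degree at least two share an iterate as soon as an orbit of one meets an orbit of the other in an infinite set. Wang \cite{Wa} obtained the same conclusion for finite Blaschke products. Pakovich obtained it first for tame rational functions \cite{Pa23} and recently for all rational functions \cite{Pa26}. These are Mordell--Lang statements of rank two, since the two exponents vary independently.

All these proofs apply the theorem of Siegel or of Faltings to the curves $f^n(x)=g^m(y)$, and no such tool is available in higher dimension. There, Ghioca and Nguyen \cite{GN} treated affine maps of linear spaces and of semiabelian varieties, and Abboud \cite{Ab} treated loxodromic automorphisms of affine surfaces. In this paper we allow arbitrary rational maps, and we replace equality by an arbitrary algebraic correspondence.

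Let $f\colon X\dashrightarrow X$ and $g\colon Y\dashrightarrow Y$ be dominant rational maps of irreducible complex quasi-projective varieties. Let $\calO_f(x)$ and $\calO_g(y)$ be well defined forward orbits, and write $\delta(f)$ for the first dynamical degree. A \emph{correspondence} is an irreducible subvariety $V\subset X\times Y$ whose two projections are dominant and generically finite.

We say that the two orbits have a \emph{good prime} if there are a finitely generated ring $R\subset\CC$, a maximal ideal $\mathfrak m$ of $R$, and smooth quasi-projective models over $R_{\mathfrak m}$ of dense open subsets of $X$ and $Y$, with the following property. For all large $n$, the point $f^n(x)$ (resp.\ $g^n(y)$) is an $R_{\mathfrak m}$-point of the model, and $f$ (resp.\ $g$) extends to an \'etale morphism near its reduction. We shall prove

\begin{theorem}\label{main}
Suppose that $\delta(f)>1$, $\delta(g)>1$, and that $\calO_f(x)$ and $\calO_g(y)$ have a good prime. Let $V\subset X\times Y$ be a correspondence of dimension at least two. If $V\cap(\calO_f(x)\times\calO_g(y))$ is Zariski dense in $V$, then $V$ is invariant under $f^k\times g^l$ for some $k,l\ge1$.
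\end{theorem}

When $V$ is the diagonal, the conclusion says that $f$ and $g$ have a common iterate. For \'etale maps no arithmetic hypothesis remains, however $V$ ramifies.

\begin{corollary}\label{etale}
Let $f$ and $g$ be \'etale endomorphisms, for instance automorphisms, with $\delta(f)>1$ and $\delta(g)>1$. Every correspondence of dimension at least two which meets a product $\calO_f(x)\times\calO_g(y)$ in a Zariski dense set is invariant under some $f^k\times g^l$ with $k,l\ge1$.
\end{corollary}

Abboud \cite{Ab} proved this for automorphisms of affine surfaces when $V$ is the graph of an automorphism. Combining our argument with the known results for curves, we also get

\begin{corollary}\label{projective}
Let $f,g$ be endomorphisms of $\PP^N$ of degree at least two, and suppose that $\calO_f(x)$ and $\calO_g(y)$ have a good prime. Let $Z$ be a component of positive dimension of the Zariski closure of $\calO_f(x)\cap\calO_g(y)$. Then some iterates $f^k$ and $g^l$ preserve $Z$ and agree on it. In particular, if the intersection is infinite then $\deg f$ and $\deg g$ are multiplicatively dependent.
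\end{corollary}

A good prime is what the $p$-adic method of Bell, Ghioca and Tucker \cite{BGT} requires for a single orbit. Whether a given prime is good is a finite computation. For example, if $f,g$ are endomorphisms of $\PP^N$ over $\QQ$ whose reductions have no base point and no critical point in $\PP^N(\mathbb F_p)$, then $p$ is good for all pairs of rational points. We do not know how to remove the hypothesis for ramified maps. The heuristics of \cite{B6} suggest that it can fail in large dimension.

The proof plays two properties of one formal curve against each other. At a good prime the orbit of $x$ lies on flow lines of a $p$-adic vector field. Each pair of returns to $V$ yields an algebraic symmetry of the germ of such a flow line. Unless the return times satisfy a very special relation, these symmetries make the germ rigid, so that its Taylor coefficients are algebraic and have small heights. But the flow line passes through infinitely many rational points, and a transcendence argument shows that the heights cannot be so small in dimension at least two.

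Section \ref{facts} collects preliminary facts. Section \ref{lemma} constructs the symmetries and proves the main lemma, which concerns a functional equation. Rigidity is proved in Section \ref{rigidity} and the height bound in Section \ref{heights}. Section \ref{speciality} contains the transcendence argument, and Section \ref{proof} completes the proofs.

Several techniques are borrowed. The flows are those of \cite{BGT} and \cite{Po}. The recursion in Section \ref{rigidity} is modelled on the theory of formal solutions of algebraic differential equations \cite{Ma}. Small divisors are counted as by Siegel \cite{Si} and P\"oschel \cite{Poe}. Section \ref{speciality} is a determinant form of Bost's slope method \cite{Bo}, with several points on one $p$-adic disk as in \cite{BCL}.

Throughout, $[\tau^k]\psi$ or $\psi_k$ is the coefficient of $\tau^k$ in a series $\psi$. We write $\psi_{<k}$ and $\psi_{\ge k}$ for the two truncations. The letter $C$ denotes positive constants which may change from line to line.

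\section{Facts from Diophantine and $p$-adic geometry}\label{facts}

We shall use three known results.

\begin{theorem}[Siegel, Lang \cite{La}]\label{siegel}
An affine curve with at least three points at infinity has only finitely many points with coordinates in a given finitely generated domain of characteristic zero. In particular, an equation $u+u'=c$ with $c\neq0$ has only finitely many solutions in a finitely generated multiplicative group.
\end{theorem}

\begin{theorem}[Baker \cite{Ba}]\label{baker}
Let $\lambda,\omega\in\CC$ be algebraic with $|\lambda|=1$. There is $C$ such that $|\lambda^n-\omega|\ge(2n)^{-C}$ for all $n\ge1$ with $\lambda^n\ne\omega$.
\end{theorem}

\begin{theorem}[Dinh--Nguy\^en \cite{DN}]\label{degree}
Two dominant rational self-maps which are semiconjugate by a dominant generically finite map have the same first dynamical degree.
\end{theorem}

Assume now that the orbits have a good prime. Let $K$ be the fraction field of $R$ and $p$ the characteristic of $R/\mathfrak m$.

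\begin{lemma}\label{flow}
There is an absolute value $|\cdot|$ on $K$ with $|p|=1/p$ which restricts to the Gauss norm on $\QQ(c_1,\dots,c_r)$ for some transcendence basis $c_1,\dots,c_r$, and which has the following property. Let $\LL$ be the completed algebraic closure of the completion of $K$. There is an iterate $F$ of $f$ such that each $f^n(x)$ with $n$ large lies in a closed ball $\BB\subset X(\LL)$ on which $F$ is the time one map of an analytic flow $F^s$, $|s|\le p$. The ball lies in an affine open set whose coordinates are bounded by $1$ on $\BB$. In these coordinates $F=(F_1/F_0,F_2/F_0,\dots)$, where the $F_i$ are polynomials over $K$ and $|F_0|=1$ on $\BB$. The same holds for an iterate $G$ of $g$.
\end{lemma}

\begin{proof}
An exceptional divisor of the normalized blow-up of $\mathfrak m$ defines a discrete valuation dominating $R_{\mathfrak m}$. Its residue field has transcendence degree $r$ over $\mathbb F_p$, and we take for the $c_i$ lifts of a transcendence basis. Let $\pi$ be a uniformizer.

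The reduced orbit ends in a cycle. Let $(A,\mathfrak n)$ be the local ring of the model at a point $\bar x$ of this cycle. An iterate of $f$ which fixes $\bar x$ is \'etale there, so it acts on the finite ring $A/\mathfrak n^j$ by an automorphism. A further iterate $F$ therefore acts trivially. Take \'etale coordinates $\zeta_i\in\mathfrak n$, and let $\BB$ be the ball $|\zeta_i|\le|\pi|$ in the residue class of $\bar x$. In the coordinates $\zeta_i/\pi$ the map $F$ is congruent to the identity modulo $\pi^{j-1}$. For large $j$, \cite[Theorem 1]{Po} interpolates its iterates by a flow defined for $|s|\le1$. Replacing $F$ by $F^p$ gives $|s|\le p$. For the affine coordinates, use an affine neighbourhood of $\bar x$ in the model.
\end{proof}

We shall freely replace $K$ by finite extensions inside $\LL$. A nonzero analytic function on a closed disk over $\LL$ has finitely many zeros; we call this the \emph{identity theorem}. The next lemma is a variant of Moriwaki's construction \cite{Mo}. For a number field it is the usual product formula.

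\begin{lemma}\label{product}
Let $U\subset\CC^r$ be open and nonempty. There is a set of absolute values $v$ of $K$, with a measure $\mu$, such that:
\begin{enumerate}
\item[(i)] for $e\in K^*$ we have $\int\log|e|_v\,d\mu=0$, and $|e|_v=1$ for all but finitely many non-archimedean $v$;
\item[(ii)] each prime $q$ lies under finitely many $v$; these satisfy $|q|_v=1/q$ and have total mass $1$, and the absolute value $v_0$ of Lemma \ref{flow} occurs with positive mass;
\item[(iii)] the archimedean $v$ have total mass $1$ and come from embeddings which send $(c_1,\dots,c_r)$ into $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
After multiplying the $c_i$ by a large integer prime to $p$, we may assume that $U$ contains a product of circles of radius $1$. On $\QQ(c_1,\dots,c_r)$ take three families of absolute values:
\begin{itemize}
\item those given by the points of this torus with algebraically independent coordinates, with Haar probability measure;
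\item the Gauss norm at each prime, with mass $1$;
\item $\exp(-\ord_A)$ for each nonconstant irreducible $A\in\ZZ[c_1,\dots,c_r]$ up to sign, with mass the mean of $\log|A|$ on the torus.
\end{itemize}
The last masses are nonnegative by Jensen's formula. Unique factorization gives (i). Extend to $K$ with the weights (local degree)/(degree).
\end{proof}

We extend $\mu$ to finite extensions of $K$ in the same way. A \emph{bound} is a function $b(v)=C\sum_{e\in\Sigma}\log^+|e|_v$, where $\Sigma\subset K$ is finite and contains $2$. It is integrable and vanishes at almost all non-archimedean places.

An \emph{algebraic germ} is a germ of map between smooth varieties at $K$-points which is a composite of $K$-rational maps and local inverses of \'etale ones. By the method of majorants, its Taylor coefficients of degree $n\ge1$ have absolute value at most $\exp(nb(v))$, for some bound $b$. For a vector $\psi$ of series in $K[[\tau]]$ we put
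\[
R_v(\psi,k)=\max_{1\le n\le k}\frac{\log^+|\psi_n|_v}{n},\qquad
\ind(\psi)=\limsup_{k\to\infty}\frac1{\log k}\int R_v(\psi,k)\,d\mu .
\]
We call $\ind(\psi)$ the \emph{index} of $\psi$. Composing $\psi$ with an algebraic germ increases $R_v$ by at most a bound, so it does not increase the index.

Finally, a set of positive integers is \emph{$H$-sparse} if its elements, and the gaps between them, are all at least $H$. A \emph{$k$-tree} is a finite rooted tree labelled by integers in $[1,k]$, in which the label of each vertex exceeds that of each child and is at least the sum of the labels of the children.

\begin{lemma}\label{tree}
At most $2k/H$ vertices of a $k$-tree have labels in a given $H$-sparse set. In particular a $k$-tree has at most $2k$ vertices.
\end{lemma}

\begin{proof}
These vertices form a forest under the ancestor relation. Define the excess of such a vertex as its label minus the labels of its children in this forest. The excesses are nonnegative and their sum is at most $k$. A vertex with at most one child has excess at least $H$. There are no more vertices with several children than there are leaves.
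\end{proof}

\section{The main lemma}\label{lemma}

From now on the orbits have a good prime, and $V\subset X\times Y$ is an irreducible subvariety of dimension $N\ge2$ which meets $\calO_f(x)\times\calO_g(y)$ in a Zariski dense set. We assume that $V$ is generically finite over the closures $X_0\subset X$ and $Y_0\subset Y$ of its projections. No assumption is made on dynamical degrees.

Choose a sequence of points of the intersection which eventually leaves each of the countably many proper closed $K$-subvarieties of $V$. Every subsequence is then dense in $V$. After passing to a subsequence and moving $x,y$ along their orbits, these points are of the form $(\theta(n),\vartheta(m))$, where
\[
\theta(s)=F^s(x),\qquad\vartheta(s)=G^s(y).
\]
We may also assume that the pairs $(n,m)$ converge in $\ZZ_p^2$.

By the identity theorem $\theta$ takes values in $X_0$. Its image is Zariski dense there, so $F$ and the flow $F^s$ preserve $X_0$. It follows that $X_0$ is smooth along $\theta$ and that $\theta$ is an immersion. The same holds for $\vartheta$ and $Y_0$.

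Since $V\ne X_0\times Y_0$, the condition $(\theta(s),\vartheta(s'))\in V$ defines a proper analytic subset of the bidisk. One of its Puiseux branches at the limit point contains infinitely many of our pairs. We obtain nonconstant analytic functions $\alpha,\beta$, bounded by $1$ on a closed disk $\DD$ about $0$, such that
\[
P(z)=\big(\theta(\alpha(z)),\vartheta(\beta(z))\big)
\]
maps $\DD$ onto a Zariski dense subset of $V$. We call $P$ \emph{the branch}. Put $a=d\alpha/d\beta$, and let primes on functions on $\DD$ denote $d/d\alpha$. The branch is \emph{special} if
\[
a'''=c\,a'\quad\text{for some }c\in\LL .
\]

A point $z\in\DD$ is \emph{regular} if $d\alpha$ and $d\beta$ do not vanish at $z$, and $V$ is \'etale over $X_0$ and $Y_0$ at $P(z)$. All but finitely many points are regular. At a regular point, $V$ is the graph of an invertible germ $V_z$ from $X_0$ to $Y_0$.

A \emph{return sequence} is a convergent sequence $z_0,z_1,\dots$ of distinct regular points such that all $P(z_i)$ are rational over one finite extension of $K$, and such that
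\[
n_i=\alpha(z_i)-\alpha(z_0),\qquad m_i=\beta(z_i)-\beta(z_0)
\]
are integers. Our construction provides one. In Sections \ref{lemma}--\ref{heights} we fix an arbitrary one, enlarge $K$ accordingly, and write $z_\infty$ for its limit. The algebraic germs
\[
w_i=V_{z_0}^{-1}\circ G^{-m_i}\circ V_{z_i}\circ F^{n_i}
\]
of $X_0$ fix the point $o=\theta(\alpha(z_0))$. They preserve the formal curve $\calC$ parametrized by $t\mapsto\theta(\alpha(z_0)+t)$. Let $\sigma_i(t)=\lambda_it+\cdots$ be the restriction of $w_i$ to $\calC$, and let $S_i(t)$ be the matrix of its action on the normal bundle of $\calC$ in $X_0$.

These data interpolate in $i$. Trivialize the normal bundles of $\theta$ and $\vartheta$ by means of the flows. Then $V$ induces a map between them whose matrix $B$ is meromorphic on $\DD$ and invertible at regular points. Expand functions at $z_0$ in the parameter $s=\alpha-\alpha(z_0)$, and write $\beta-\beta(z_0)=\phi(s)$, so that $a=1/\phi'$. Put
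\[
\sigma_s(t)=\phi^{-1}\big(\phi(s+t)-\phi(s)\big),\qquad S_s(t)=B(\sigma_s(t))^{-1}B(s+t).
\]
The coefficients of these series in $t$ are expansions of meromorphic functions on $\DD$. Their values at $z_i$ are the coefficients of $\sigma_i$ and $S_i$. In particular $\lambda_i=\lambda(z_i)$, where $\lambda=a(z_0)/a$.

Call a sequence $(e_i)$ of nonzero elements of a field \emph{exponential} if, after finitely many terms are discarded, we have $\prod e_i^{k_i}=1$ for every finitely supported family of integers with $\sum k_i\,(1,n_i,m_i)=0$.

\begin{mainlemma}\label{ml}
Suppose that the branch is not special. Let $\Omega\supset\LL$ be a field, let $\kappa\in\Omega$ and $e_i\in\Omega^*$, and let $\eta\ne0$ be a vector of series in $\Omega[[t]]$ such that
\begin{equation}\label{semi}
e_i\Big(\frac{\sigma_i}{\lambda_it}\Big)^{\kappa}\,\eta\circ\sigma_i=S_i\,\eta\qquad\text{for all }i.
\end{equation}
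Then $\kappa+\ord\eta$ is an integer $\le0$, and the sequence $(e_i\lambda_i^{-\kappa})$ is exponential. The same holds if every $S_i$ is replaced by $1$.
\end{mainlemma}

The power in \eqref{semi} is a binomial series. The equation says that the section $t^\kappa\eta$ is invariant up to scalars. The lemma therefore holds for any parameter on $\calC$ and any frame of the normal bundle.

\begin{proof}
For the last assertion take $B=1$ in what follows. The lowest coefficient $\eta_j$ of $\eta$ is an eigenvector of each $S_i(0)$, with eigenvalue $e_i\lambda_i^j$. These eigenvalues lie in $\LL$, so there is also such a common eigenvector over $\LL$. Hence $e_i=e(z_i)$ for a meromorphic function $e$ on $\DD$.

Each coefficient of \eqref{semi} is now a finite $\Omega$-linear relation between values of meromorphic functions at $z_i$. By the identity theorem it holds identically, and we expand it at $z_0$. With $\chi=t^\kappa\eta$ and $\tilde e(s)=e(s)\lambda(s)^{-\kappa}$, the result is
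\[
\tilde e(s)^{-1}B(s+t)\chi(t)=(B\chi)(\sigma_s(t)).
\]
The derivation $a(s)\partial_s+(a(s+t)-a(s))\partial_t$ kills $\phi(s+t)-\phi(s)$, hence also the right side. Writing $r=s+t$ and $\gamma=a\tilde e'/\tilde e$, we get
\[
\big(a(r)-a(r-t)\big)\chi'(t)-\gamma(r-t)\chi(t)=-a(r)B(r)^{-1}B'(r)\chi(t).
\]
Expand this in powers of $r$. On the left we obtain scalar differential operators in $t$ which do not lower the order. By the equation, they preserve the finite dimensional space $W\subset t^\kappa\Omega[[t]]$ spanned by the components of $\chi$. A nonzero $\chi_0\in W$ of highest order is therefore an eigenvector of all of them. With $\omega=\chi_0'/\chi_0$ this gives
\begin{equation}\label{fe}
\big(a(r)-a(s)\big)\,\omega(r-s)=\gamma(s)+\gamma_1(r)
\end{equation}
for some series $\gamma_1$. Applying $\partial_r\partial_s$ yields
\[
\big(a'(r)+a'(s)\big)\,\omega'(t)+\big(a(r)-a(s)\big)\,\omega''(t)=0.
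\]

We have $a'\ne0$, since the branch is not special. Suppose that $\omega'\ne0$. The lowest term in $t$ shows that $\omega'$ has order $-2$. So
\[
a(r)-a(s)=\big(a'(r)+a'(s)\big)\big(t/2+k_2t^2+k_3t^3+\cdots\big)
\]
with constants $k_j$. Expanding about $(r+s)/2$ and comparing coefficients of $t^3$, we find $a'''/24=a'''/8+2k_3a'$. This makes the branch special, a contradiction.

Hence $\omega$ is constant and $\chi_0$ has order $0$. Since this is the highest order in $W$, the number $\kappa+\ord\eta$ is an integer $\le0$. In particular $\tilde e$ is meromorphic on $\DD$. By \eqref{fe}, $\gamma+\omega a$ is a constant $\omega_1$, that is,
\[
d\tilde e/\tilde e=-\omega\,d\alpha+\omega_1\,d\beta .
\]
Both constants lie in $\LL$, because $a$ is not constant. Near $z_\infty$ the function $\tilde e$ is thus a constant times the exponential of an affine function of $\alpha$ and $\beta$. So $(\tilde e(z_i))$ is exponential.
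\end{proof}

\section{Rigidity of the flow line}\label{rigidity}

In this section and the next, the branch is not special. Choose \'etale $K$-coordinates $(\tau,y)$ on $X_0$, centred at $o$, in which $\calC$ is a graph $y=h(\tau)$ with $h\in\tau\LL[[\tau]]^{N-1}$. Let $w=(w^{(1)},w^{(2)})$ belong to the group generated by the $w_i$. Invariance of $\calC$ means that $\Phi_w(h)=0$, where
\[
\Phi_w(h)=h\big(w^{(1)}(\tau,h)\big)-w^{(2)}(\tau,h).
\]
The linearization of $\Phi_w$ at $h$ is
\[
\calL_w\eta=\eta\circ\sigma-S\eta,\qquad\sigma=w^{(1)}(\tau,h),\quad S=\partial_yw^{(2)}-h'(\sigma)\,\partial_yw^{(1)} .
\]
Here $\sigma$ is the restriction of $w$ to $\calC$, and $S$ is its action on the normal bundle. Taylor's formula gives, for $k\ge2$,
\begin{equation}\label{taylor}
\Phi_w(h_{<k})=-\calL_wh_{\ge k}+O(\tau^{2k-1}).
\end{equation}
In particular, if $\lambda=\sigma'(0)$, then
\begin{equation}\label{rec1}
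\big(\lambda^k-S(0)\big)h_k=-[\tau^k]\,\Phi_w(h_{<k}).
\end{equation}

\begin{proposition}\label{rigid}
Some $\lambda_i$ is not a root of unity, and the coefficients of $h$ lie in a finite extension of $K$. Moreover, the group generated by the $w_i$ contains an element $u$ whose restriction to $\calC$ is tangent to the identity but is not the identity.
\end{proposition}

\begin{proof}
Let $\partial$ be a derivation of $\LL$ over $K$. Applying it to $\Phi_{w_i}(h)=0$ gives $\calL_{w_i}(\partial h)=0$ for all $i$. Since $\partial h$ vanishes at $0$, the Main Lemma with $\kappa=0$ shows that $\partial h=0$. Hence every coefficient of $h$ is algebraic over $K$.

The $\lambda_i$ lie in $K(h_1)$, which contains only finitely many roots of unity. If they were all roots of unity then $a$ would be constant, by the identity theorem, and the branch would be special. So some $\lambda_j$ is not a root of unity. For $w=w_j$ and large $k$, equation \eqref{rec1} expresses $h_k$ rationally in the earlier coefficients. This gives the finite extension.

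Choose a parameter $\eta$ on $\calC$ which linearizes $\sigma_j$. If all the $\sigma_i$ commuted, then $\eta\circ\sigma_i=\lambda_i\eta$ for all $i$. This contradicts the Main Lemma with $S_i=1$, because $\ord\eta=1$. So we can take a commutator for $u$.
\end{proof}

We enlarge $K$ so that it contains the coefficients of $h$. The element $u$ provides a second recursion, whose denominators are polynomial in $k$.

\begin{lemma}\label{parabolic}
There are an integer $\rho\ge0$, a nonzero $Q\in K[\kappa]$ and matrices $M_0,\dots,M_\rho$ over $K[\kappa]$ such that, for every $k$ and every $\eta=O(\tau^k)$,
\[
Q(k)\,\eta_k=\sum_{j=0}^{\rho}M_j(k)\,[\tau^{k+j}]\,\calL_u\eta .
\]
\end{lemma}

\begin{proof}
Write $\sigma=\tau+c\tau^{m+1}+\cdots$ with $c\ne0$ and $m\ge1$. For an indeterminate $\kappa$, the operator $\calL_u$ acts on $\tau^\kappa K(\kappa)[[\tau]]^{N-1}$ with coefficients polynomial in $\kappa$. We claim that it is injective.

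Suppose that $\chi\circ\sigma=S\chi$, and let $\chi_0\ne0$ be a component of $\chi$, of order $\kappa+j$. The operator $\nabla\varphi=(\varphi\circ\sigma-\varphi)/(c\tau^m)$ sends $\tau^{\kappa+j}$ to $(\kappa+j)\tau^{\kappa+j}+\cdots$. Each $\nabla^l\chi_0$ is a $K((\tau))$-linear combination of the $N-1$ components of $\chi$. So there is a relation $\sum_{l<N}b_l\nabla^l\chi_0=0$ with $b_l\in K[[\tau]]$ not all vanishing at $0$. Its lowest term gives $\sum b_l(0)(\kappa+j)^l=0$, which is impossible. This proves the claim.

The kernels of $\calL_u$ modulo $\tau^{\kappa+\rho+1}$ form an inverse system of finite dimensional spaces with zero limit. By the Mittag-Leffler property, for some $\rho$ the coefficient of $\tau^\kappa$ vanishes on this kernel. It is then a $K(\kappa)$-linear function of the first $\rho+1$ coefficients of the image. Clear denominators and put $\kappa=k$.
\end{proof}

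Together with \eqref{taylor} this gives, for $k\ge\rho+2$,
\begin{equation}\label{rec2}
Q(k)\,h_k=-\sum_{j=0}^{\rho}M_j(k)\,[\tau^{k+j}]\,\Phi_u(h_{<k}).
\end{equation}

\section{A bound for heights}\label{heights}

The goal of this section is

\begin{theorem}\label{index}
If the branch is not special, the measure $\mu$ can be chosen so that $\ind(h)<\infty$. If moreover $z_\infty$ is regular, then $\ind(h)=0$.
\end{theorem}

We begin by showing that denominators appear late. For a non-archimedean place $v$, let $q_v$ be its residue characteristic if this is positive, and put $q_v=\infty$ otherwise.

\begin{lemma}\label{late}
Let $E=1/2$; if $z_\infty$ is regular, let $E$ be any positive number. For all but finitely many non-archimedean $v$, the coefficients $h_n$ with $n\le Eq_v$ are $v$-integral.
\end{lemma}

\begin{proof}
Suppose that infinitely many $v$ fail, and let $n=n(v)\le Eq_v$ be the first index with $|h_n|_v>1$. Fix a nonprincipal ultrafilter on these places; in this proof ``almost all'' refers to it. The ultraproduct $\Omega$ of the residue fields contains $K$. Each coefficient of $h$ is integral outside finitely many places, so $n(v)\to\infty$. Let $\kappa\in\Omega$ be the class of $n$, and $e_i\in\Omega^*$ the class of $\lambda_i^n$.

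Fix $w$ in the group generated by the $w_i$, and fix $j\ge0$. For almost all $v$ the series $\Phi_w(h_{<n})$ is integral. By \eqref{taylor},
\begin{equation}\label{integral}
[\tau^{n+j}]\,\calL_wh_{\ge n}\quad\text{is $v$-integral for almost all }v.
\end{equation}
Put $H_j=\max_{0\le l\le j}|h_{n+l}|_v$, so that $H_j>1$. Apply Lemma \ref{parabolic} to $h_{\ge n+j}$, which is $h_{\ge n}$ minus its first $j$ terms. With \eqref{integral}, this gives $|Q(n+j)h_{n+j}|_v\le H_{j-1}$ for each $j\ge1$ and almost all $v$. Choose $j_0$ such that $Q(\kappa+j)\ne0$ for $j>j_0$. Then for each $j>j_0$ we have $H_j=H_{j_0}$ for almost all $v$.

Divide $\tau^{-n}h_{\ge n}$ by a scalar of absolute value $H_{j_0}$ and reduce each coefficient. This produces a nonzero $\eta\in\Omega[[\tau]]^{N-1}$, which satisfies \eqref{semi} by \eqref{integral}. Embed $\Omega$ and $\LL$ in a common field over $K$. The Main Lemma shows that $\kappa\in\ZZ$.

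Since $n\to\infty$, almost all $v$ then have finite $q_v$, and $n=\kappa+lq_v$ with $l\ge1$. As $q_v\to\infty$, this is impossible for $E=1/2$. For general $E$ the integer $l$ is bounded, hence constant for almost all $v$. Then $e_i\lambda_i^{-\kappa}$ is the image of $\lambda_i^l$ under the ultraproduct of the Frobenius maps, which is an injective endomorphism of $\Omega$. By the Main Lemma, $(\lambda_i^l)$ is exponential.

As $z_\infty$ is regular, $\log(a/a(z_\infty))$ is analytic near $z_\infty$. By what we have just shown, its values at the $z_i$ with $i$ large are an affine function of $(n_i,m_i)$. The identity theorem gives $da/a=k_1d\alpha+k_2d\beta$ with constants $k_1,k_2$. Thus $a'=k_1a+k_2$ and $a'''=k_1^2a'$, so the branch is special. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{index}]
Fix $w=w_i$ whose multiplier $\lambda=\lambda_i$ is not a root of unity. We may assume that $K$ contains the eigenvalues of the differential $Dw$ at $o$.

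\smallskip\noindent\emph{Archimedean places.}
Choose $\xi\in\CC^r$ with algebraically independent coordinates, such that no embedding of $K$ over $\xi$ sends a transcendental eigenvalue of $Dw$ to the unit circle. Fix an embedding over $\xi$. Linearizing $\sigma_i$, we get a parametrization $\psi$ of $\calC$ over $K$ with $w(\psi(\tau))=\psi(\lambda\tau)$. For large $k$,
\[
|\psi_k|\le\epsilon_k\sum_{j\ge2}C^j\!\!\sum_{n_1+\dots+n_j=k}\!\!|\psi_{n_1}|\cdots|\psi_{n_j}|,\qquad\epsilon_k=\max\big(1,\|(\lambda^k-Dw)^{-1}\|\big).
\]
With all $\epsilon_k=1$, this recursion has geometric growth. Hence $\log|\psi_k|\le Ck+\sum\log\epsilon_n$, where $n$ runs over the large labels of some $k$-tree.

If $|\lambda|\ne1$, the $\epsilon_n$ are bounded. If $|\lambda|=1$, then $\lambda$ is algebraic and
\[
\log\epsilon_n\le C+\sum_\omega\log^+|\lambda^n-\omega|^{-1},
\]
where $\omega$ runs over the algebraic eigenvalues, with multiplicity. Apply Theorem \ref{baker} to $\omega$ and to $1$. It shows that the large $n$ with $|\lambda^n-\omega|<e^{-j}$ form a $C^{-1}e^{j/C}$-sparse set. By Lemma \ref{tree}, summed over $j$, we get $\log|\psi_k|\le Ck$. The same type of bound follows for $h_k$.

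Only finitely many elements of $K$ enter into the constants. The estimate is therefore uniform for embeddings over a small neighbourhood $U$ of $\xi$. We take the measure $\mu$ which Lemma \ref{product} attaches to $U$. Then $R_v(h,k)$ is uniformly bounded at the archimedean places.

\smallskip\noindent\emph{The shape of the recursions.}
Scale $Q$ and the $M_j$ so that the coefficients of $Q$ are integral over $\ZZ[c_1,\dots,c_r]$. The norm of $Q$ is a polynomial in the $c_i$ with coefficients in $\ZZ[\kappa]$. Let $Q_0$ be $\kappa$ times a nonzero one of these coefficients, and put $d=\deg Q_0\ge1$. Then $|Q(n)|_v\ge|Q_0(n)|_v$ whenever $q_v<\infty$.

Put $\nu=\rho+1$, and choose $k_0\ge2\nu$ beyond the integer roots of $Q$ and $Q_0$. Replacing $y$ by $y-h_{<k_0}(\tau)$ changes neither the operators $\calL$ nor the assertions to be proved. So we assume $h=O(\tau^{k_0})$.

The right sides of \eqref{rec1} and \eqref{rec2} are polynomials in the components of the $h_n$ with $k_0\le n<k$. Consider a monomial with factors taken from $h_{n_1},\dots,h_{n_l}$. Counting powers of $\tau$ in $\Phi$ gives $\sum(n_i-1)\le k+\rho-1$. It follows that
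\begin{equation}\label{weights}
\sum(n_i-\nu)\le k-\nu .
\end{equation}
Indeed, this is trivial for $l\le1$, and for $l\ge2$ the left side is at most $k+\rho-1-2\rho$.

Thus a system of inequalities $|h_k|_v\le e^{\delta_k}\max\prod|h_{n_i}|_v$, with $\delta_k\ge0$ and the maximum taken over such monomials, gives
\begin{equation}\label{sum}
\log|h_k|_v\le\sum\delta_n,
\end{equation}
where $n-\nu$ runs over the labels of a $k$-tree. Since $n\ge2\nu$, the shift by $\nu$ affects sparseness by at most a factor $2$.

\smallskip\noindent\emph{A fixed non-archimedean place.}
Rescale $\tau$ and $y$ so that $u^{(1)}$ has integral coefficients and $u^{(2)}$ has bounded ones. This is possible because the coefficient of $\tau$ in $u^{(1)}$ is $1$. By \eqref{rec2} we may take $\delta_n=C_v+\log^+|Q(n)|_v^{-1}$. If $q_v=\infty$, this is bounded.

If $q_v=q$, then $\delta_n\le C_v+\ord_qQ_0(n)\cdot\log q$. Let $\calN_j$ be the set of $n\ge k_0$ with $q^j\mid Q_0(n)$. Such an $n$ is at least $C^{-1}q^{j/d}$. It also lies within $q$-adic distance $Cq^{-j/d}$ of a root of $Q_0$. Here $C$ depends only on $Q_0$. So $\calN_j$ is a union of $d$ sets which are $C^{-1}q^{j/d}$-sparse. In both cases, \eqref{sum} and Lemma \ref{tree} show that $R_v(h,k)$ is bounded as $k\to\infty$.

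\smallskip\noindent\emph{The remaining places.}
Let $E$ be as in Lemma \ref{late}. By the previous step we may discard any finite set of places. Then Lemma \ref{late} gives $R_v(h,k)=0$ whenever $Eq_v\ge k$. For the other places put $q=q_v$. We may assume that:
\begin{itemize}
\item $q\ge E$, and $Q_0$ is nonzero modulo $q$;
\item $u$, $w$ and the $M_j$ are integral;
\item $\lambda$ is a unit whose order in the residue field exceeds $E$.
\end{itemize}
By \eqref{rec2} we may take $\delta_n=\ord_qQ_0(n)\cdot\log q$. By Lemma \ref{late} and \eqref{rec1} we may even take $\delta_n=0$, unless
\[
n>Eq,\qquad q\mid Q_0(n),\qquad|\det(\lambda^n-S(0))|_v<1 .
\]
The order of $\lambda$ in the residue field is infinite or prime to $q$. So these $n$ form a union of at most $dN$ sets which are $Eq$-sparse. Consequently
\[
R_v(h,k)\le C\log q\sum_{j\ge1}\min\Big(\frac1{Eq},\,q^{-j/d}\Big)\le\frac{C\log q}{Eq},
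\]
with $C$ independent of $E$ and $v$. Summing over the primes $q<k/E$ gives $\ind(h)\le C/E$. Take $E=1/2$ for the first assertion, and let $E\to\infty$ for the second.
\end{proof}

\section{Speciality of the branch}\label{speciality}

We now bound the index from below. This is where $N\ge2$ is used.

\begin{proposition}\label{lower}
There is $c>0$, depending only on $F$, $K$ and $\mu$, with the following property. Let $t_1,\dots,t_L\in\LL$ satisfy $|t_l|\le1$ and be pairwise incongruent modulo $\ZZ$. Suppose that the germ of $\theta$ at each $t_l$ has a formal reparametrization $\psi_l$ with $\ind(\psi_l)\le\gamma$, whose coefficients lie in an extension $K_l$ of $K$ of degree at most $\Delta$. Then $cL\le\Delta\gamma$.
\end{proposition}

\begin{proof}
Use the affine coordinates of Lemma \ref{flow}. For some integer $d\ge2$ and some bound $b$, the map $F^j$ is given by polynomials of degree at most $d^j$ with coefficients of absolute value at most $\exp(b(v)d^j)$. Their common denominator $F_{j,0}$ has absolute value $1$ on $\BB$.

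Choose two coordinates which are algebraically independent on $X_0$. Let $\mathcal E$ be the space of polynomials in them with partial degrees less than $D$, so that $\dim\mathcal E=D^2$. For $1\le l\le L$ and $j,k\ge0$, define a linear form on $\mathcal E$ by
\[
\ell_{l,j,k}(A)=[\tau^k]\,\big(F_{j,0}^{2D}\cdot A\circ F^j\big)(\psi_l(\tau)).
\]
Give it the weight $n=k+d^{4j}$. For each monomial $A$ and a suitable bound $b$,
\begin{equation}\label{trivial}
\log|\ell_{l,j,k}(A)|_v\le kR_v(\psi_l,k)+b(v)\big(k+Dn^{1/4}\big).
\end{equation}

Order the triples $(l,j,k)$ by increasing weight. Suppose that $A$ has coefficients bounded by $1$ in $\LL$ and is killed by all forms preceding $\ell_{l,j,k}$. The function $A\circ\theta$ is bounded by $1$ on $|t|\le p$. It vanishes to order at least $k$ at $t_l+j$. It also vanishes to order at least $n/2$ at each other point $t_{l'}+j'$ with $d^{4j'}\le n/2$. All these points are distinct and lie in the unit disk. The Schwarz lemma gives
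\begin{equation}\label{schwarz}
\log|\ell_{l,j,k}(A)|\le-\frac{L\log p}{8\log d}\,n\log n+O(n).
\end{equation}

Let $K'\subset\LL$ be a finite Galois extension of $K$ containing all the $K_l$. List the Galois conjugates of the forms, in the order of their triples, and retain each one which is independent of its predecessors. Since $\theta$ is Zariski dense in $X_0$, the forms have no common kernel. So we retain $D^2$ forms, and their determinant $J$ in the monomial basis is a nonzero element of $K'$.

The places above $v_0$ contribute to the product formula $\mu(v_0)$ times the mean of $\log|\varrho J|$ over $\varrho\in\mathrm{Gal}(K'/K)$. Now $|\varrho J|$ is at most the product of the norms of its rows, each restricted to the common kernel of the earlier rows. The earlier rows span all conjugates of the forms of earlier triples. For a proportion at least $1/\Delta$ of the $\varrho$, a given row is the form $\ell_{l,j,k}$ itself, and \eqref{schwarz} applies to it. In all other cases, and at all other places, we use \eqref{trivial}. With $c=\mu(v_0)\log p/(8\log d)$, the product formula gives
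\[
0\le\sum_{\text{rows}}\Big(\big(\gamma-cL/\Delta+o(1)\big)\,n\log n+CDn^{1/4}\Big).
\]
Here $o(1)$ refers to $n\to\infty$, and neither it nor $C$ depends on $D$. The archimedean factor $(D^2)!$ has been absorbed in the last term.

Suppose that $cL>\Delta\gamma$. Then each summand is at most $C'D^{4/3}-n$. So at least half of the $D^2$ rows have weight at most $2C'D^{4/3}$. But only $O(D^{4/3}\log D)$ forms have such a weight. This is a contradiction for large $D$.
\end{proof}

\begin{theorem}\label{special}
The branch is special.
\end{theorem}

\begin{proof}
Suppose not, and fix a return sequence. By Theorem \ref{index}, the curve $\calC$ has a parametrization over $K$ of finite index $\gamma$.

Choose a small closed disk of regular points about $z_0$ on which $\beta$ is a coordinate. For some $e$, each $m\in p^e\NN$ determines a point $z(m)$ of this disk with $\beta(z(m))=\beta(z_0)+m$. The second component of $P(z(m))$ is $K$-rational. So $P(z(m))$ has degree at most $\Delta$ over $K$, where $\Delta$ is the degree of $V$ over $Y_0$.

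The algebraic germ $V_{z(m)}^{-1}\circ G^m\circ V_{z_0}$ is defined over the field of $P(z(m))$. It carries $\calC$ to the germ of $\theta$ at $\alpha(z(m))$, which therefore has a parametrization of index at most $\gamma$. By Proposition \ref{lower}, the numbers $\alpha(z(m))$ fall into finitely many classes modulo $\ZZ$.

Choose infinitely many $m$ which give the same class and converge in $\ZZ_p$. Since $\theta(s+1)=F(\theta(s))$, the fields of definition of the corresponding points $P(z(m))$ are totally ordered by inclusion. Their degrees are bounded, so they all lie in one finite extension of $K$. These $z(m)$ thus form a new return sequence, and its limit is regular. For this sequence, Theorem \ref{index} gives a germ of $\theta$ of index $0$. This contradicts Proposition \ref{lower} with $L=\Delta=1$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

It remains to integrate the equation of a special branch. Theorem \ref{main} is the case $X_0=X$, $Y_0=Y$ of

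\begin{theorem}\label{general}
Under the assumptions of Section \ref{lemma}, the iterates $F$ and $G$ preserve $X_0$ and $Y_0$. Either $V$ is invariant under $F^k\times G^l$ for some $k,l\ge1$, or one of $F|_{X_0}$ and $G|_{Y_0}$ has dynamical degree $1$.
\end{theorem}

\begin{proof}
The first assertion was proved in Section \ref{lemma}. We use the return sequence constructed there. It tends to $0$, and $\alpha(z_i)$, $\beta(z_i)$ are integers tending to $+\infty$.

By Theorem \ref{special}, near $0$ the function $a$ is either a polynomial of degree at most $2$ in $\alpha$, or a linear combination of $1$ and $e^{\pm\omega(\alpha-\alpha(0))}$ with $\omega\ne0$. Put $\xi=\alpha$ in the first case and $\xi=e^{\omega(\alpha-\alpha(0))}$ in the second. Then $d\xi/d\beta$ is a nonzero polynomial of degree at most $2$ in $\xi$. Solving this Riccati equation gives
\[
\xi=M(\xi^*),\qquad\text{where}\quad\xi^*=\beta\quad\text{or}\quad\xi^*=e^{\omega^*(\beta-\beta(0))},
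\]
and $M$ is a M\"obius transformation.

The values of $\alpha$ and $\beta$ at the $z_i$ are integers, and those of the exponentials lie in a finitely generated group. So the graph of $M$, in the appropriate product of copies of $\mathbb A^1$ and $\mathbb G_m$, has infinitely many points over a finitely generated ring. By Theorem \ref{siegel} it has at most two points at infinity.

\smallskip\noindent\emph{Case (i)}, both or neither of $\xi,\xi^*$ are exponentials. If both are, then $M$ preserves $\{0,\infty\}$. If neither is, then $M$ has rational coefficients and is unbounded at infinity, so it is affine. Either way $\alpha$ and $\beta$ satisfy an affine relation. The corresponding line contains the integer points $(\alpha(z_i),\beta(z_i))$, so it has a primitive direction $(k,l)$ with $k,l\ge1$. By the identity theorem, the points
\[
\big(\theta(\alpha(z_0)+ks),\ \vartheta(\beta(z_0)+ls)\big),\qquad|s|\le1,
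\]
all lie in $V$. They are dense in $V$, so $V$ is invariant under $F^k\times G^l$.

\smallskip\noindent\emph{Case (ii)}, exactly one is an exponential. By symmetry we may assume $\xi=\alpha$. The pole of $M$ is then $0$ or $\infty$. After changing the sign of $\omega^*$ if necessary,
\[
\alpha-A_0=A_1e^{\omega^*(\beta-\beta(0))}
\]
with constants $A_0$ and $A_1\neq0$. The distinct numbers $u_i=\alpha(z_i)-A_0$ lie in a finitely generated group. For any field automorphism $\iota$ of $\LL$ they satisfy $u_i-\iota(u_i)=\iota(A_0)-A_0$. By Theorem \ref{siegel} the right side vanishes. Hence $A_0\in\QQ$.

Take $i$ large and $j$ much larger. Then $k=u_j/u_i$ is a rational number greater than $1$, and $l=\beta(z_j)-\beta(z_i)$ is a positive integer. Adding $l$ to $\beta$ multiplies $\alpha-A_0$ by $k$. So for $s$ near $\alpha(0)$, the two points
\[
\theta(s),\qquad\theta\big(k(s-A_0)+A_0\big)
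\]
are related by $V$ to a point of $Y_0$ and to its image under $G^l$, respectively. The Zariski closure of the set of these pairs is therefore a correspondence in $X_0\times X_0$. It is invariant under $F^n\times F^{kn}$ whenever $n$ and $kn$ are positive integers and $|n|$ is small. Theorem \ref{degree} gives $\delta(F|_{X_0})^n=\delta(F|_{X_0})^{kn}$, so $\delta(F|_{X_0})=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{etale}]
The two orbits are Zariski dense, so they enter the smooth loci, which \'etale maps preserve. Spread out these loci, the maps and the points over a finitely generated ring, so that the models are smooth and the maps are \'etale. Every maximal ideal is then a good prime.
\end{proof}

\begin{proof}[Proof of Corollary \ref{projective}]
Let $V$ be the diagonal of $Z\times Z$. As in Section \ref{lemma}, the maps $F$ and $G$ preserve $Z$ and have orbits in $Z$ with infinite intersection. Their restrictions to $Z$ are polarized, so they have dynamical degree greater than $1$.

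If $\dim Z\ge2$, apply Theorem \ref{general}. If $Z$ is a curve, its normalization has genus at most one, and $F,G$ induce on it endomorphisms of degree at least two with infinitely intersecting orbits. Such endomorphisms have a common iterate, by \cite[Theorem 1]{Pa26} in genus zero and by \cite[Theorem 1.4]{GN} in genus one. Finally, if $f^k=g^l$ on $Z$, then pulling back a hyperplane gives $(\deg f)^k=(\deg g)^l$.
\end{proof}

The assumption on dynamical degrees in Theorem \ref{main} cannot be dropped. On $\mathbb A^1\times\mathbb G_m$ take $f(t,u)=(t+1,3u)$, $g(t,u)=(2t,u^2)$ and $x=y=(1,3)$. The orbit $\calO_g(y)=\{(2^m,3^{2^m}):m\ge0\}$ is Zariski dense and is contained in $\calO_f(x)$, but $f$ and $g$ have no common iterate.

\end{document}
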